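\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\term}[1]{\textbf{\emph{#1}}}

\title{Minimal Rectangle Exchange Maps with Lebesgue Spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a minimal rectangle exchange map of the unit square with countable Lebesgue spectrum. Thus a map which cuts a square into finitely many rectangles and translates them can be spectrally isomorphic to a Bernoulli shift. The proof uses a renormalization scheme for cocycles with values in the infinite dihedral group. We also show that this spectrum is typical for the domain exchange maps which Alevy, Kenyon and Yi obtain from cut-and-project sets. For every Galois lattice, and for almost every lattice, it occurs almost surely after a $C^\infty$-small random perturbation of the domain.
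\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X\subset\R^2$ be a bounded region, divided by finitely many smooth curves into finitely many \term{tiles}, which need not be connected.

\begin{defn}
A \term{domain exchange map (DEM)} is a map $T$ which translates each tile, in such a way that the images again tile $X$. It is a \term{rectangle exchange map (REM)} if $X$ and the tiles are rectangles with horizontal and vertical sides. It is \term{minimal} if every well-defined orbit is dense.
\end{defn}

A DEM preserves area, so $Uf=f\circ T$ is a unitary operator on $L^2(X)$. It neither stretches nor shears, and two points can separate only when a cut passes between them. This paper is about how much randomness cutting alone can produce.

\begin{defn}
The map $T$ has \term{countable Lebesgue spectrum} if the functions of mean zero in $L^2(X)$ have an orthonormal basis of the form
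\[\{f_j\circ T^m ~:~ j\ge1,\ m\in\Z\}.\]
\end{defn}

This is the spectrum of a Bernoulli shift and of a hyperbolic toral automorphism. It implies mixing, so by a theorem of Katok \cite{Ka} no interval exchange transformation has it.

Alevy, Kenyon and Yi \cite{AKY} gave a general construction of minimal DEMs. Let $L\subset\R^2\times\R$ be a lattice and write its elements as $\eta=(v_\eta,t_\eta)$. We always assume that $\eta\mapsto t_\eta$ is injective and that the vectors $v_\eta$ are dense in $\R^2$.

\begin{defn}
The \term{cut-and-project DEM} on a smooth Jordan domain $X$ is the map $T_X(x)=x+v_\eta$, where $\eta\in L$ has the least $t_\eta>0$ subject to $x+v_\eta\in X$.
\end{defn}

This is a first return map of the vertical flow on $\R^3/L$, so it is minimal and ergodic \cite[Section 2]{AKY}. We say that $L$ has \term{Roth type} if for every $\varepsilon>0$ there is $c>0$ such that
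\[|v_\eta|\ge c\,(1+|t_\eta|)^{-1/2-\varepsilon}\qquad\text{for all }\eta\ne0.\]
Almost every lattice has Roth type, by Siegel's mean value formula. So do the \term{Galois lattices} used in \cite{AKY}, which are the images of rings $\Z[\lambda]$ under the three real embeddings of a totally real cubic integer $\lambda$. Indeed, the three coordinates of a nonzero point of such a lattice have a nonzero integer product.

\subsection{Main Results}

\begin{thm}\label{thm:rem}
There is a REM of the unit square which has countable Lebesgue spectrum. It is minimal, and every well-defined orbit is equidistributed.
\end{thm}

In Section \ref{sec:smooth} we define a random perturbation $X$ of a given smooth domain $X_0$. Its law does not depend on the lattice, and it can be made arbitrarily small in the $C^\infty$ topology.

\begin{thm}\label{thm:smooth}
Let $L$ have Roth type and let $X_0$ be a Jordan domain with $C^\infty$ boundary. Almost surely, the cut-and-project DEM $T_X$ has countable Lebesgue spectrum. In particular, the domains for which this holds are dense in the $C^\infty$ topology.
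\end{thm}

Both proofs are second moment arguments. The spectral density at frequency $\theta$ is a series whose $n$-th term is an integral of $e^{2\pi i\theta r_n}$, where $r_n$ is a return time. We make $r_n$ a sum of independent random contributions, so that the cancellations they produce multiply. A smooth boundary has room for unboundedly many such contributions. A REM has only a fixed number. Each of them must then save a power of $n$, with an exponent which does not tend to zero with $\theta$. We achieve this by attaching signs to the contributions. The signed sums grow exponentially under renormalization, and this magnifies small frequencies.

\subsection{Background}

The study of REMs goes back to Haller \cite{Ha}. Much of what is known about their long-term behavior comes from renormalization schemes for special families, such as those of Hooper \cite{Ho} and of Alevy, Kenyon and Yi \cite{AKY}. Among general results, Buzzi \cite{Bu} proved that polygonal piecewise isometries have zero topological entropy. The maps in both of our theorems have zero metric entropy by Abramov's formula. In dimension one, Katok's theorem is complemented by the theorem of Avila and Forni \cite{AF} that a typical irreducible interval exchange which is not a rotation is weakly mixing. We know of no earlier example of a piecewise isometry with finitely many piecewise smooth tiles which has Lebesgue spectrum.

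The closest results are of two kinds. The first concerns flows which shear. Fayad \cite{Fa} found mixing time changes of linear flows on the $3$-torus, and Fr\k{a}czek and Lema\'nczyk \cite{FL} found mixing special flows over planar rotations with discontinuous roofs. Fayad, Forni and Kanigowski \cite{FFK} proved countable Lebesgue spectrum for certain area-preserving flows on the $2$-torus. The second kind concerns first return maps to sets which are merely measurable. De la Rue \cite{dlR} showed that every aperiodic ergodic map induces one of Lebesgue maximal spectral type, and Abdedou, Fayad and Thouvenot \cite{AFT} obtained countable Lebesgue spectrum.

Several ideas in the proof have earlier sources. Random cocycles were used to produce Lebesgue spectrum by Helson and Parry \cite{HP}. Proposition \ref{prop:crit} obtains infinite multiplicity from nearly uncorrelated functions, as does the criterion of \cite{FFK}. The use of two rotations which are never rigid at the same time follows \cite{Fa}. Our switches are two-point extensions of the kind introduced by Veech \cite{Ve}. The product bound in Lemma \ref{lem:riesz} is modeled on Bufetov and Solomyak \cite{BS}. Lemma \ref{lem:drift} is a simple instance of the exclusion argument of \cite{AF}, carried out with a drift function as in Eskin and Margulis \cite{EM}. All of the estimates we need are proved below.

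\section{A criterion for Lebesgue spectrum}

We write $\T=\R/\Z$ and $e(\theta)=e^{2\pi i\theta}$. The fractional part of $x$ is $\{x\}$ and its distance to $\Z$ is $\|x\|$. Throughout, $M$ runs over the powers of two.

Let $T$ be an invertible measure-preserving map of a standard finite measure space $X$. The spectral measure $\mu_{f,g}$ on $\T$ is defined by $\langle U^mf,g\rangle=\int e(-m\theta)\,d\mu_{f,g}$. Let $Y\subset X$ meet almost every orbit.

\begin{defn}
A \term{labeling} of the returns to $Y$ is a countable family of bounded measurable functions $m_\gamma:Y_\gamma\to\Z$, with $\gamma\in\Gamma$ and $Y_\gamma\subset Y$, such that for almost every $y\in Y$ the map $\gamma\mapsto m_\gamma(y)$ is a bijection from $\{\gamma:y\in Y_\gamma\}$ onto $\{m>0:T^my\in Y\}$.
\end{defn}

Put $R_\gamma y=T^{m_\gamma(y)}y$. For bounded functions $f,g$ on $Y$, extended by zero to $X$, define the trigonometric polynomials
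\[I_\gamma(f,g;\theta)=\int_{Y_\gamma}e(\theta m_\gamma(y))\,f(R_\gamma y)\,\overline{g(y)}\,dy.\]
Pairing with a smooth function of $\theta$ and expanding it in its Fourier series shows that, as distributions,
\begin{equation}\label{eq:series}
\mu_{f,g}=\langle f,g\rangle+\sum_\gamma I_\gamma(f,g;\theta)+\sum_\gamma\overline{I_\gamma(g,f;\theta)}.
\end{equation}

Now let $X$, $T$, $Y$ and the labeling depend measurably on a point of a probability space $\Omega$. Assume that $Y$ is always a subset of a fixed standard finite measure space $Z$, and that $\Gamma$ is fixed and is partitioned into finite sets $\Gamma_M$.

\begin{prop}\label{prop:crit}
Let $E\subset\T$ be finite. Suppose that the following hold.
\begin{enumerate}
\item For each smooth $\psi$ vanishing near $E$ there are $C,c>0$ such that
\[\E\int_\T\Big|\psi(\theta)\sum_{\gamma\in\Gamma_M}I_\gamma(f,g;\theta)\Big|^2d\theta\le CM^{-c}\]
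for all $M$ and all non-random $f,g$ on $Z$ with $|f|,|g|\le1$.
\item There are a non-random $\chi:Z\to S^1$ and real numbers $a_\gamma\notin\Z$ such that $\chi\circ R_\gamma=e(a_\gamma)\chi$ on $Y_\gamma$, and $\int_B\chi^j\to0$ as $|j|\to\infty$ for every measurable $B\subset Z$.
\end{enumerate}
Then almost surely the part of $U$ with spectrum in $\T\setminus E$ has Lebesgue spectrum of infinite multiplicity.
\end{prop}

\begin{proof}
Let $\Theta$ be an open arc whose closure misses $E$. By (1), the series \eqref{eq:series}, summed by blocks, converges in $L^2(\Omega\times\Theta)$ and almost surely in $L^2(\Theta)$. So $\mu_{f,g}$ is almost surely absolutely continuous on $\Theta$. Countably many $f$ span a dense subspace of $L^2(Y)$, and the spaces $U^mL^2(Y)$ span a dense subspace of $L^2(X)$. Hence the spectrum off $E$ is absolutely continuous.

Let $F_{jl}\in L^2(\Omega\times\Theta)$ be the density for $f=\chi^j$ and $g=\chi^l$. We have
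\[I_\gamma(\chi^j,\chi^l;\theta)=e(ja_\gamma)\int_{Y_\gamma}e(\theta m_\gamma)\,\chi^{j-l}.\]
The tails of \eqref{eq:series} are small uniformly in $j$ and $l$, so we may take limits term by term. We find that in $L^2(\Omega\times\Theta)$ the $F_{jl}$ are bounded, that $F_{jl}\to0$ as $|j-l|\to\infty$, and that $\frac1r\sum_{j=1}^rF_{jj}$ tends to $|Y|$, the measure of $Y$.

Let $B\subset\Omega\times\Theta$ be the set where the Hermitian matrix $(F_{jl})_{j,l\ge1}$ has rank at most $d$. On $B$, the Cauchy--Schwarz inequality for the eigenvalues gives
\[\Big|\frac1r\sum_{j\le r}F_{jj}\Big|^2\le\frac d{r^2}\sum_{j,l\le r}|F_{jl}|^2.\]
Integrating and letting $r\to\infty$ gives $\int_B|Y|^2=0$, so $B$ is null. In the direct integral decomposition of $U$, the matrix $(F_{jl}(\theta))$ is a Gram matrix of vectors in the fiber over $\theta$. That fiber is therefore infinite dimensional for Lebesgue almost every $\theta$.
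\end{proof}

The next lemma reduces condition (1) to a bound on individual terms.

\begin{lem}\label{lem:orth}
Let $I_\gamma$ be $O(M)$ trigonometric polynomials, each with coefficients of total modulus $O(1)$. Suppose that the frequencies of $I_\gamma$ lie within $W$ of a real number $\tau_\gamma$, and that each unit interval contains $O(1)$ of the $\tau_\gamma$. Then for fixed smooth $\psi$ and $\varepsilon>0$,
\[\int\Big|\psi\sum_\gamma I_\gamma\Big|^2\lesssim(W+M^\varepsilon)\sum_\gamma\int|\psi I_\gamma|^2+M^{-1}.\]
\end{lem}

\begin{proof}
The Fourier coefficients of $|\psi|^2$ decay faster than any power. So a pair with $|\tau_\gamma-\tau_{\gamma'}|>2W+M^\varepsilon$ contributes $O(M^{-3})$. For the other pairs use $2|I_\gamma I_{\gamma'}|\le|I_\gamma|^2+|I_{\gamma'}|^2$.
\end{proof}

\section{Constructing REMs from switches}

Fix the absolute constants $\kappa=10^6$ and $H=126\kappa$.

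\subsection{Rotations}
A rotation number is \term{$K$-admissible} if it has the form $\alpha=\alpha_0$, where
\[\alpha_k=\frac1{a_k-\alpha_{k+1}}\in(0,1)\]
and the $a_k$ are even integers in $[20H,K]$. Note that $1/a_k<\alpha_k<1/(a_k-1)$. Put $\delta_{-1}=1$ and $\delta_k=\alpha_0\cdots\alpha_k$. These numbers satisfy the recursion $x_{k+1}=a_kx_k-x_{k-1}$. Let $q_k$ and $p_k$ be its solutions with $(q_{-1},q_0)=(0,1)$ and $(p_{-1},p_0)=(-1,0)$. Then
\[\delta_k=q_k\alpha-p_k\qquad\text{and}\qquad q_k\delta_{k-1}-q_{k-1}\delta_k=1.\]
It follows that $\alpha$ is irrational, that $p_k$ and $q_k$ are coprime, and that
\begin{equation}\label{eq:sizes}
1\le q_k\delta_{k-1}\le2,\qquad \frac1{a_k}\le\lambda_k\le\frac3{a_k},\qquad\text{where }\lambda_k=q_k\delta_k.
\end{equation}

\subsection{Switches}
Let $b_0,b_1,\dots$ be integers with
\begin{equation}\label{eq:digits}
b_k+2\in\{\kappa,\ \kappa+2,\ 5\kappa,\ 25\kappa,\ 125\kappa\}.
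\end{equation}
They are even and satisfy $22\le b_k\le H-3$. Put $t_k=\sum_{j\ge k}b_j\delta_j$, so that $0<t_k<\delta_{k-1}/4$.

Let $D$ be the infinite dihedral group $\Z\rtimes\{\pm1\}$, with product $(j,\sigma)(j',\sigma')=(j+\sigma j',\sigma\sigma')$. Its elements $(j,-1)$ are involutions, called reflections. The \term{switch} over $\alpha$ with digits $(b_k)$ is the function $G:\T\to D$ given by
\[G(x)=\begin{cases}(1,+1)&x\in[0,t_0),\\ (0,-1)&x\in[t_0,1-\alpha),\\ (0,+1)&x\in[1-\alpha,1).\end{cases}\]
We write
\[G_n(x)=G(x)\,G(x+\alpha)\cdots G(x+(n-1)\alpha)=(F_n(x),\sigma_n(x)).\]

\subsection{Definition of the map}
Take admissible numbers $\alpha,\alpha'$, switches $G^1,\dots,G^N$ over $\alpha$, switches $G^{N+1},\dots,G^{2N}$ over $\alpha'$, and \term{positions} $c_1,\dots,c_{2N}\in\T$. For $z=(x,y)\in\T^2$ put $z_i=x+c_i$ if $i\le N$ and $z_i=y+c_i$ if $i>N$. On $Y=\T^2\times\{\pm1\}^{2N}$ define
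\[R(z,s)=\big(z+(\alpha,\alpha'),\,(s_i\sigma_1^i(z_i))_i\big),\qquad r(z,s)=2N+1+\sum_is_iF_1^i(z_i).\]
Let $T$ be the tower over $R$ with height $r\ge1$. It acts on the triples $(z,s,j)$ with $0\le j<r(z,s)$ by increasing $j$, except that it sends the top triple to $(R(z,s),0)$. The time of the $n$-th return to the base $Y$ is
\begin{equation}\label{eq:return}
r_n(z,s)=(2N+1)n+\sum_is_iF_n^i(z_i).
\end{equation}

\begin{lem}\label{lem:isrem}
After a rearrangement of its floors, $T$ is a REM of the unit square.
\end{lem}

\begin{proof}
The number of triples over $z$ is $\sum_sr(z,s)=4^N(2N+1)=:Q$, which does not depend on $z$. Number them lexicographically from $0$ to $Q-1$ and place the $k$-th at $z+(k,0)$. The numbering is constant on the cells of a finite rectangular grid in $[0,1)^2$. This identifies the tower with $[0,Q)\times[0,1)$. Refine the grid by its preimage under the rotation and by the lines $x=1-\alpha$ and $y=1-\alpha'$. Then $T$ is a translation on each cell of each of the $Q$ squares. Finally, rescale the horizontal axis by $1/Q$.
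\end{proof}

\section{Analysis of a switch and its renormalization}

In this section $\alpha$ is a fixed $K$-admissible number and $G$ is a switch over it.

\subsection{The renormalization scheme}

\begin{lem}\label{lem:renorm}
The first return map of the rotation to $[0,\delta_{k-1})$ is $z\mapsto z+\delta_k\bmod\delta_{k-1}$. The word of values of $G$ read before returning is constant on each of
\[[0,t_k),\qquad[t_k,\delta_{k-1}-\delta_k),\qquad[\delta_{k-1}-\delta_k,\delta_{k-1}).\]
These three words $B_k,A_k,C_k$ have lengths $q_k$, $q_k$ and $q_k-q_{k-1}$. As elements of $D$, the word $A_k$ is a reflection, $B_k=(h_k,+1)$ and $C_k=(h_k-h_{k-1},+1)$, where
\begin{equation}\label{eq:h}
h_{-1}=h_0=1,\qquad h_{k+1}=(b_k+2)h_k-h_{k-1}.
\end{equation}
Moreover, $|F_n(x)|\le4H^k(n/q_k+1)$ for all $n$, $k$ and $x$.
\end{lem}

\begin{proof}
The assertions about the return map and the words hold for $k=0$. Assume them for $k$, and write $a=a_k$ and $b=b_k$. Recall that $\delta_{k-1}=a\delta_k-\delta_{k+1}$ and $t_k=b\delta_k+t_{k+1}$. For $z\in[0,\delta_k)$, consider the points $z,z+\delta_k,\dots$ in $[0,\delta_{k-1})$. There are $a$ of them if $z<\delta_k-\delta_{k+1}$, and $a-1$ otherwise. The number in $[0,t_k)$ is $b+1$ if $z<t_{k+1}$, and $b$ otherwise. Only the last lies in the third interval, and it is mapped to $z+\delta_{k+1}\bmod\delta_k$. Hence
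\begin{equation}\label{eq:words}
B_{k+1}=B_k^{b+1}A_k^{a-b-2}C_k,\quad A_{k+1}=B_k^{b}A_k^{a-b-1}C_k,\quad C_{k+1}=B_k^{b}A_k^{a-b-2}C_k.
\end{equation}
This gives the lengths. It also gives the values in $D$, since $a-b$ is even and $A_k^2=1$.

The size $|(j,\sigma)|=|j|$ is subadditive and invariant under inversion. A prefix of a word of level $k+1$ has the form $B_k^iA_k^jP$, where $i\le b+1$ and $P$ is a prefix of a word of level $k$. Since $A_k^j\in\{1,A_k\}$ and $b+3\le H$, induction shows that prefixes of level $k$ have size at most $H^k$. An orbit segment of length $n$ consists of at most $2n/q_k+2$ subwords of words of level $k$, each of size at most $2H^k$.
\end{proof}

Define the \term{narrow zone} and the \term{wide zone} of level $k$ to be the sets of $z\in\T$ with
\[\lambda_k\le\{q_kz\}\le20\lambda_k\qquad\text{and}\qquad H\lambda_k\le\{q_kz\}\le1-4\lambda_k\]
respectively.

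\begin{lem}\label{lem:zones}
Let $i\in\{1,2\}$. On each arc of the narrow zone, $G_{iq_k}$ is a constant conjugate of $B_k^i$. On each arc of the wide zone it is a constant conjugate of $A_k^i$.
\end{lem}

\begin{proof}
Write $z=(jp_k+u)/q_k\bmod1$ with $u=\{q_kz\}$ and $0\le j<q_k$. The integer $j$ is constant on each arc. We have $z=z_0+j\alpha$, where
\[z_0=(u-j\delta_k)/q_k\in(u/q_k-\delta_k,\ u/q_k].\]
The points $z_0$, $z_0+\delta_k$ and $z_0+2\delta_k$ all lie in $[0,t_k)$ if $z$ is in the narrow zone. By \eqref{eq:sizes} they all lie in $[t_k,\delta_{k-1}-\delta_k)$ if $z$ is in the wide zone. Now
\[G_{iq_k}(z)=G_j(z_0)^{-1}\,G_{iq_k}(z_0)\,G_j(z_0+i\delta_k).\]
The middle factor is $B_k^i$ or $A_k^i$. Both $G_j(z_0)$ and $G_j(z_0+i\delta_k)$ equal the prefix of length $j$ of $B_k$ or $A_k$.
\end{proof}

\subsection{Averaging over the position}
We compare two orbit segments of length $n$ which start at $c$ and at $c+w$.

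\begin{defn}
Level $k$ \term{separates} $(n,w)$ if each of $\|q_kn\alpha\|$, $\|q_kw\|$ and $\|q_k(w+n\alpha)\|$ is at least $2H\lambda_k$.
\end{defn}

This notion does not depend on the digits $b_k$. For $\theta\in\T$ and signs $s,s'$, define a function on $D$ by
\[\Phi_{s,s'}(j,\sigma)=e(\theta sj)\,\one[s'=s\sigma].\]

\begin{lem}\label{lem:riesz}
Let $\mathcal K$ be a finite set of levels which separate $(n,w)$. Then
\[\Big|\int_\T\Phi_{s,s'}(G_n(c))\,\overline{\Phi_{s,s'}(G_n(c+w))}\,dc\Big|\le\prod_{k\in\mathcal K}\Big(1-\frac{\|2\theta h_k\|^2}K\Big).\]
If $\Phi_{s,s'}$ is replaced by a homomorphism $\chi:D\to\{\pm1\}$ with $\chi(A_0)\ne\chi(B_0)$, the left side is at most $(1-1/K)^{|\mathcal K|}$.
\end{lem}

\begin{proof}
Call the integrand $\Psi(c)$ and let $k\in\mathcal K$. If $c$ is in the narrow zone of level $k$, then $c+n\alpha$, $c+w$ and $c+w+n\alpha$ are in the wide zone. We have
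\begin{equation}\label{eq:shift}
G_n(z+i\delta_k)=G_{iq_k}(z)^{-1}\,G_n(z)\,G_{iq_k}(z+n\alpha).
\end{equation}
By Lemma \ref{lem:zones}, $G_{2q_k}$ equals $(\pm2h_k,+1)$ in the narrow zone and is trivial in the wide zone. So on each arc of the narrow zone
\begin{equation}\label{eq:phase}
\Psi(c+2\delta_k)=e(\pm2\theta h_k)\,\Psi(c),
\end{equation}
with a sign which is constant on the arc.

Choose $\ell>\max\mathcal K$. Put $\Psi_\ell=\Psi$ and, going downwards,
\[\Psi_k(c)=\frac1{a_k}\sum_{j=0}^{a_k-1}\Psi_{k+1}(c+j\delta_k).\]
These functions have the same integral, and $\sup|\Psi_k|\le\sup|\Psi_{k+1}|$. The value $\Psi_{k+1}(c)$ is an average of values $\Psi(c+\tau)$ with $0\le\tau\le\sum_{i>k}(a_i-1)\delta_i\le2\delta_k$. So for $k\in\mathcal K$, the function $\Psi_{k+1}$ also satisfies \eqref{eq:phase} whenever $\lambda_k\le\{q_kc\}\le18\lambda_k$.

For any $c$, the points $q_kc+j\lambda_k$ with $0\le j\le a_k-3$ leave no gap longer than $3\lambda_k$ in $\T$, because $a_k\lambda_k\ge1$. One of them lies in $[\lambda_k,18\lambda_k]$. The terms $j$ and $j+2$ of $\Psi_k(c)$ then differ by the factor $e(\pm2\theta h_k)$. Since $|1+e(\phi)|\le2-\|\phi\|^2$, we get
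\[\sup|\Psi_k|\le\big(1-\|2\theta h_k\|^2/K\big)\sup|\Psi_{k+1}|.\]
This proves the first bound.

For the second, \eqref{eq:words} shows that $\chi(A_k)\chi(B_k)=-1$ for every $k$. Then \eqref{eq:shift} with $i=1$ gives $\Psi(c+\delta_k)=-\Psi(c)$ in the narrow zone, and the terms $j$ and $j+1$ cancel.
\end{proof}

\subsection{Averaging over the digits}
From now on the digits $b_k$ are independent and uniformly distributed over the five values in \eqref{eq:digits}. The point of the next lemma is that $c$ does not depend on $\theta$.

\begin{lem}\label{lem:drift}
Given $\varepsilon>0$ and $K$ there are $C,c>0$ with the following property. If $2\theta\notin\Z$, and $\mathcal K\subset\{0,\dots,\ell-1\}$ is a non-random set with $|\mathcal K|\ge\varepsilon\ell$, then
\[\E\prod_{k\in\mathcal K}\Big(1-\frac{\|2\theta h_k\|^2}K\Big)\le\frac C{\|2\theta\|}\,e^{-c\ell}.\]
\end{lem}

\begin{proof}
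By \eqref{eq:h}, the points $u_k=(2\theta h_k,2\theta h_{k-1})\in\T^2$ form a Markov chain with steps $S_m(x,y)=(mx-y,x)$, where $m=b_k+2$. Since $m$ is even, each automorphism $S_m$ permutes
\[\Sigma=\{(0,0),\ (\tfrac12,0),\ (0,\tfrac12)\}.\]
We first show that the chain spends little time near $\Sigma$.

Use the norm $|(x,y)|=\max(|x|,|y|/\kappa)$ on $\R^2$, and let $v=(x,y)\ne0$. Always $|S_mv|\ge|v|/H$. Unless $y/x\in(m/2,2m)$, we have
\[|S_mv|\ge|mx-y|\ge\tfrac12\max(m|x|,|y|)\ge\tfrac\kappa2|v|.\]
The exception occurs for at most two of the five values of $m$, and $(\kappa/2)^3>H^2$. So the bounded random variable $\log(|S_mv|/|v|)$ has mean bounded below by a positive constant. Hence there are $\nu,\gamma\in(0,1)$ with $\E|S_mv|^{-\nu}\le\gamma|v|^{-\nu}$ for all $v\ne0$.

Let $V(u)=\operatorname{dist}(u,\Sigma)^{-\nu}$. The last inequality applies near $\Sigma$, and $V(S_mu)$ is bounded when $u$ is away from $\Sigma$. Thus $\E V(S_mu)\le\gamma V(u)+C_0$ for all $u\notin\Sigma$. Let $\gamma_1=(1+\gamma)/2$, and choose $d\ge1$ so large that $\gamma_1^{\varepsilon/2}(1+C_0/d)<1$. In one step, the expectation of $V+d$ is multiplied by at most $1+C_0/d$. It is multiplied by at most $\gamma_1$ if $u$ lies in a sufficiently small open neighborhood $\mathcal U$ of $\Sigma$. If $n_*$ is the number of $k<\ell$ with $u_k\in\mathcal U$, it follows that
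\[\E\,\gamma_1^{-n_*}\le(1+C_0/d)^\ell\,(V(u_0)+d).\]
Since $u_0=(2\theta,2\theta)$, we have $V(u_0)\le\kappa/\|2\theta\|$. Markov's inequality now gives
\[\Prob(n_*\ge\varepsilon\ell/2)\le C\|2\theta\|^{-1}e^{-c\ell}.\]

If $\kappa x-y$ and $(\kappa+2)x-y$ both vanish in $\T$, then $(x,y)\in\Sigma$. By compactness there is $\eta>0$ such that, given $u_{k-1}\notin\mathcal U$, we have $\|2\theta h_k\|\ge\eta$ with probability at least $1/5$. Let $\Pi$ be the product in the lemma, let $c_1=\eta^2/5K$, and let $n^*$ be the number of $k\in\mathcal K\setminus\{0\}$ with $u_{k-1}\notin\mathcal U$. Conditioning one step at a time gives $\E[\Pi\,(1-c_1)^{-n^*}]\le1$. Since $n^*\ge\varepsilon\ell-1-n_*$,
\[\E\,\Pi\le(1-c_1)^{\varepsilon\ell/2-1}+\Prob(n_*\ge\varepsilon\ell/2).\qedhere\]
\end{proof}

\section{The spectrum of the REM}

\subsection{Counting the separating levels}
Let $\alpha$ be $K$-admissible, let $M\ge K$, and let $\ell\ge0$ be the least index with $M\delta_\ell<K$. Then
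\begin{equation}\label{eq:ell}
K\le M\delta_{\ell-1}<K^2\qquad\text{and}\qquad\ell\ge\frac{\log M}{\log K}-2.
\end{equation}
Let $M\le n<2M$. We call $w\in\T$ \term{bad} for $n$ if fewer than $\ell/\log_2K$ of the levels $k<\ell$ separate $(n,w)$.

Let $y_k$ be a nearest integer to $n\delta_k$, so that $y_{-1}=n$, and put
\[d_k=y_{k+1}-a_ky_k+y_{k-1}\qquad(0\le k<\ell).\]
Since $n\delta_k\equiv q_kn\alpha$ and $\delta_{k+1}-a_k\delta_k+\delta_{k-1}=0$, we have
\begin{equation}\label{eq:dk}
|d_k|\le a_k\|q_kn\alpha\|+1\le a_k.
\end{equation}
Give $d_k$ the weight $1$ if $|d_k|\le7H$, and the weight $1/a_k$ otherwise. Let $\omega(n)$ be the product of these $\ell$ weights. For given $a_k$, the possible values of $d_k$ have total weight at most $14H+3$. Put
\[C_1=162H,\qquad C_2=3(14H+3).\]
It is essential that these constants do not depend on $K$.

\begin{lem}\label{lem:bad}
The set of $w$ which are bad for $n$ has measure at most $C_1^\ell\,\omega(n)$.
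\end{lem}

\begin{proof}
For bad $w$, let $S$ be the set of non-separating levels $k<\ell$ with $|d_k|>7H$. The product of $a_k$ over the separating levels is at most $2^\ell$, so $\prod_{k\in S}a_k^{-1}\le2^\ell\omega(n)$. For $k\in S$, \eqref{eq:sizes} and \eqref{eq:dk} give $\|q_kn\alpha\|\ge2H\lambda_k$. So either $\|q_kw\|$ or $\|q_k(w+n\alpha)\|$ is less than $2H\lambda_k$. There are at most $3^\ell$ ways to choose $S$ and one alternative for each of its elements. Fix one such choice.

The condition at level $k$ confines $w$ to $q_k$ equally spaced arcs of length $4H\delta_k$. If $k'>k$ then $\delta_kq_{k'}\ge1$, so each of these arcs meets at most $9H\delta_kq_{k'}$ arcs of level $k'$. Going through $S$ in increasing order, we find that the conditions define a set of measure at most $\prod_{k\in S}9H\lambda_k\le(27H)^\ell\prod_{k\in S}a_k^{-1}$.
\end{proof}

\begin{lem}\label{lem:weights}
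\begin{enumerate}
\item For every $K$-admissible $\alpha$,
\[\sum_{M\le n<2M}\omega(n)\le(2K^2+1)^2\,C_2^\ell.\]
\item Let the $a_k$ be independent, with $\Prob(a_k=a)=1/(\Lambda a)$ for even $a\in[20H,K]$, where $\Lambda=\Lambda(K)$ is the normalizing constant. Then for each $n\in[M,2M)$ and each $j$,
\[\E\big[\omega(n)\,\one[\ell=j]\big]\le2K^2\,(C_2/\Lambda)^j.\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Running the recursion backwards, we recover $n$ from $d_0,\dots,d_{\ell-1}$ and the two integers $y_{\ell-1},y_\ell\in[0,2K^2]$.

(2) We sum the weights of all sequences $(y_0;a_0,d_0,\dots,a_{j-1},d_{j-1})$ which can occur with $\ell=j$. There are at most $2M$ choices of $y_0$. For $k<j$ we have $y_k\ge K$, so $y_{k-1}/y_k$ is within $1$ of $\delta_{k-1}/\delta_k\in(a_k-1,a_k)$. Thus $y_{k-1}$ and $y_k$ leave at most three choices of $a_k$. The choice of $d_k$ then determines $y_{k+1}$. The total weight is therefore at most $2MC_2^j$. For a sequence which occurs, \eqref{eq:ell} shows that the values $a_0,\dots,a_{j-1}$ have probability
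\[\Lambda^{-j}\prod_{k<j}a_k^{-1}\le\Lambda^{-j}\delta_{j-1}\le\Lambda^{-j}K^2/M.\qedhere\]
\end{proof}

\subsection{Choice of the parameters}
Primes denote quantities attached to $\alpha'$. Implied constants may now depend on $K$, $K'$, $N$ and $\psi$.

Since $\Lambda(K)\to\infty$, we can fix $K'$ with $\Lambda(K')\ge2HC_1C_2$. Let $\alpha'$ be the random $K'$-admissible number of Lemma \ref{lem:weights}(2), and put $\beta=1/\log_2K'$. Summing over the values of $j$ allowed by \eqref{eq:ell} gives
\begin{equation}\label{eq:second}
\E\big[(HC_1)^{\ell'}\omega'(n)\big]\lesssim M^{-\beta}\qquad(M\le n<2M).
\end{equation}

Next fix an even $K\ge20H$ with $(K-1)^{\beta/4}\ge HC_1C_2$, and let $\alpha$ be the number with all $a_k=K$. Then $(K-1)^\ell\le M$, so Lemma \ref{lem:weights}(1) gives
\begin{equation}\label{eq:first}
\sum_{M\le n<2M}(HC_1)^\ell\,\omega(n)\lesssim M^{\beta/4}.
\end{equation}
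The law of $\alpha'$ has no atoms, so $1,\alpha,\alpha'$ are almost surely rationally independent.

Apply Lemma \ref{lem:drift} to $K$ with $\varepsilon=1/\log_2K$, and to $K'$ with $\varepsilon=1/\log_2K'$. Let $c$ be the smaller of the two exponents. By \eqref{eq:ell} we can fix $N$ so large that $e^{-cN\ell}$ and $e^{-cN\ell'}$ are $O(M^{-3})$. Finally, choose the digits and the positions of the $2N$ switches uniformly at random, independently of each other and of $\alpha'$.

\subsection{Proof of Theorem \ref{thm:rem}}
We show that the REM of Lemma \ref{lem:isrem} almost surely has the stated properties.

\medskip
\textbf{Step 1: the spectrum off $E=\{0,\frac12\}$.}
Label the returns to $Z=Y$ by $n\ge1$, with $m_n=r_n$ and $\Gamma_M=[M,2M)$. Condition (2) of Proposition \ref{prop:crit} holds with $\chi=e(x)$. To check condition (1), fix $\psi$. We may assume that $M$ is large. By \eqref{eq:return}, $I_n(f,g;\theta)$ is $e((2N+1)n\theta)$ times the sum, over $s,s'\in\{\pm1\}^{2N}$, of
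\[\int_{\T^2}\prod_{i=1}^{2N}\Phi_{s_i,s_i'}\big(G^i_n(z_i)\big)\ f\big(z+n(\alpha,\alpha'),s'\big)\,\overline{g(z,s)}\,dz.\]
Write the squared modulus of this integral as an integral over two points $z$ and $z+(w,w')$, and take the expectation given $\alpha'$. It factors over the $2N$ switches.

Let $\theta$ be in the support of $\psi$. If $w$ is not bad for $n$ and $\alpha$, each of the first $N$ factors is $O(e^{-c\ell})$ by Lemmas \ref{lem:riesz} and \ref{lem:drift}, so the product is $O(M^{-3})$. The same holds if $w'$ is not bad for $n$ and $\alpha'$. By Lemma \ref{lem:bad},
\[\E\big[\,|I_n|^2\mid\alpha'\,\big]\lesssim C_1^\ell\,\omega(n)\;C_1^{\ell'}\omega'(n)+M^{-3}.\]

We have $n/q_\ell\le2K^2$ by \eqref{eq:sizes} and \eqref{eq:ell}, and likewise for $\alpha'$. By Lemma \ref{lem:renorm} and the trivial bound $|F_n|\le n$, the frequencies of $I_n$ lie within $W\lesssim\min(H^{\ell+\ell'},M)$ of $(2N+1)n$. Lemma \ref{lem:orth}, together with \eqref{eq:second} and \eqref{eq:first}, now gives
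\begin{align*}
\E\int\Big|\psi\sum_{n\in\Gamma_M}I_n\Big|^2
&\lesssim M^{\beta/4}\sum_{n\in\Gamma_M}(HC_1)^\ell\omega(n)\ \E\big[(HC_1)^{\ell'}\omega'(n)\big]+M^{-1}\\
&\lesssim M^{-\beta/2}.
\end{align*}
So Proposition \ref{prop:crit} applies.

\medskip
\textbf{Step 2: the eigenvalues $\pm1$.}
We must show that the constants are the only eigenfunctions with eigenvalue $e(\theta)$, $\theta\in E$. Such an eigenfunction is determined by its restriction to $Y$, which is a fixed vector of $\mathcal Vf=e(\theta r)\,f\circ R$. For $\theta\in E$ the factor $e(\theta r)$ does not depend on $s$. So for each $S\subset\{1,\dots,2N\}$, the operator $\mathcal V$ preserves the space of functions $f_0(z)\prod_{i\in S}s_i$. There it composes $f_0$ with the rotation and multiplies by
\[e(\theta)\prod_i\chi_i\big(G^i(z_i)\big),\qquad\text{where}\quad\chi_i(j,\sigma)=e(\theta j)\,\sigma^{\one[i\in S]}.\]
Each $\chi_i$ is a homomorphism $D\to\{\pm1\}$.

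Suppose that $\chi_i(A_0)\ne\chi_i(B_0)$ for some $i$. Let $f$ be a bounded non-random function in this space. Expand the square as in Step 1 and average over $c_i$. The second part of Lemma \ref{lem:riesz} and Lemma \ref{lem:bad} give
\[\E\,|\langle\mathcal V^nf,f\rangle|^2\lesssim\E\big[(1-1/K)^{\ell/\log_2K}+C_1^\ell\,\omega(n)\big],\]
with primes on the right if $i>N$. By \eqref{eq:first} or \eqref{eq:second}, the average of this over $n\in\Gamma_M$ tends to zero. The mean ergodic theorem shows that $f$ is almost surely orthogonal to the fixed vectors. Using a countable dense set of $f$, we see that there are none in this space.

Two cases remain. If $\theta=0$ and $S$ is empty, the fixed vectors are constant because the rotation is ergodic. If $\theta=\frac12$ and $S$ is the whole set, then for $i\le N$
\[\chi_i(G^i(z))=-e\big(\tfrac12\one_{[1-\alpha,1)}(z)\big)=-e\big(\tfrac12(\alpha+\{z\}-\{z+\alpha\})\big),\]
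and similarly for $i>N$. The multiplier is therefore cohomologous to the constant $-e(N(\alpha+\alpha')/2)$. A nonzero fixed vector would require
\[\tfrac12+\tfrac N2(\alpha+\alpha')\in\Z+\Z\alpha+\Z\alpha',\]
which rational independence excludes. Hence $T$ has countable Lebesgue spectrum.

\medskip
\textbf{Step 3: equidistribution.}
By Step 2, $R$ is ergodic. A weak limit of the empirical measures of any $R$-orbit projects to Lebesgue measure on $\T^2$. Since the fibers are finite, it is absolutely continuous. It gives no mass to the discontinuities of $R$, so it is invariant, and by ergodicity it is normalized Lebesgue measure. Thus every $R$-orbit is equidistributed. The floors of the tower are finite unions of rectangles, so the same is true of $T$. \qed

\section{Cut-and-project DEMs on smooth domains}\label{sec:smooth}

This section uses only Section 2, and its notation is independent of Sections 3--5.

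\subsection{Construction of the random domain}
Let $(a,r)$ be tubular coordinates near $\partial X_0$, where $a\in\T$ and $r$ is the outward signed distance. Fix smooth functions $\varphi,\varphi_1:\R\to[0,1]$. The first is supported in $(0,1)$ and equals $1$ on $[\frac15,\frac45]$. The second is supported in $[\frac15,\frac45]$ and equals $1$ on $[\frac25,\frac35]$. For $\xi\in\R^3$ put
\[\phi_\xi(\sigma)=(\xi_1+\xi_2\sigma)\,\varphi(\sigma)+\xi_3\,\varphi_1(\sigma).\]
Let $X$ be the domain bounded by the curve $r=\rho(a)$, where
\[\rho(a)=\sum_{J=2,4,8,\dots}A_J\sum_{i=0}^{J-1}\phi_{\xi^{J,i}}(Ja-i),\qquad A_J=\delta J^{-\log J}.\]
Here the $\xi^{J,i}$ are independent and uniform in $[0,1]^3$, and $\delta>0$ is any sufficiently small number. The series converges in $C^\infty$, and tends to zero with $\delta$, uniformly in the $\xi^{J,i}$. Constants below may depend on $L$, $X_0$, $\delta$ and a lower bound for $\|\theta\|$.

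\subsection{Counting lattice points}
Put $P(x,t)=\{x+v_\eta:0<t_\eta\le t\}$. Since $L$ has Roth type, for $t\ge1$
\begin{equation}\label{eq:sep}
\text{the vectors $v_\eta$ with $|t_\eta|\le t$ are at mutual distances}\gtrsim t^{-0.51}.
\end{equation}

\begin{lem}\label{lem:count}
If $B$ is a Jordan domain of perimeter $O(1)$ and $t\ge1$, then
\[\#(P(x,t)\cap B)=\frac{t\,|B|}{\operatorname{covol}L}+O(t^{0.7}).\]
\end{lem}

\begin{proof}
Let $\tau=t^{2/3}$. The lattice $\operatorname{diag}(\tau^{1/2},\tau^{1/2},\tau^{-1})L$ has the covolume of $L$, and its nonzero vectors have length $\gtrsim\tau^{-\varepsilon}$. By Minkowski's second theorem it has a fundamental domain of diameter $O(\tau^{2\varepsilon})$. So $L$ has one of width $O(\tau^{-1/2+2\varepsilon})$ and height $O(\tau^{1+2\varepsilon})$. Its translates which meet the boundary of $(B-x)\times(0,t]$ have total volume $O(t\tau^{-1/2+2\varepsilon}+\tau^{1+2\varepsilon})$.
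\end{proof}

Let $M$ be large. Choose $J$ with $(\log M)^3\le J<2(\log M)^3$ and write $A=A_J$. Then $A=M^{-o(1)}$ and $JA\to0$. Condition on the terms of $\rho$ with all other values of $J$, and call their sum $\rho_0$. For $0\le i<J$ use the coordinates
\[\sigma=Ja-i,\qquad h=(r-\rho_0(a))/A.\]
The $i$-th \term{cell} is the region $0<\sigma<1$, $-1<h<5$. Its area is comparable to $A/J$. In it $\partial X$ is the graph $h=\phi_\xi(\sigma)$, where $\xi=\xi^{J,i}$. Increasing $\xi_3$ by a small amount $\Delta$ adds to $X$ the \term{sliver}
\[Q=\{0<h-\xi_1-\xi_2\sigma-\xi_3\varphi_1(\sigma)\le\Delta\varphi_1(\sigma)\}.\]

\begin{lem}\label{lem:sliver}
Let $M^{0.1}\le t\le2M$ and $\mathcal N=tA/J$. Let $u$ be a shortest vector of the form $y-x-v_\zeta$ with $|t_\zeta|<t$, and suppose that $u\ne0$. Put
\[\Delta=c_0\min(1/\mathcal N,\ |u|/A),\]
where $c_0$ is a small constant. Then in $\gtrsim J$ of the cells, the sliver contains exactly one point of the disjoint union $P(x,t)\cup P(y,t)$ with probability
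\[\gtrsim\mathcal N\Delta=c_0\min(1,\ t|u|/J).\]
\end{lem}

\begin{proof}
Note that $\mathcal N=t^{1-o(1)}$. Averaging over $\xi_1$ shows that $\Prob(p\in Q)\le\Delta$ for every point $p$. If $p$ has $\sigma\in[\frac25,\frac35]$ and $h\in[\frac12,1]$, then restricting to $\xi_2,\xi_3\le\frac18$ shows that $\Prob(p\in Q)\ge\Delta/64$. By Lemma \ref{lem:count}, the expected number of points in $Q$ is $\gtrsim\mathcal N\Delta$. It suffices to show that the expected number of pairs of distinct points in $Q$ is $O(\mathcal N^2\Delta^2)$, with a constant independent of $c_0$.

Let $d$ denote distance in the coordinates $(\sigma,h)$. If $p,p'\in Q$ then
\begin{equation}\label{eq:both}
|h-h'|\le C|\sigma-\sigma'|+\Delta,
\end{equation}
and, given $\xi_3$, the point $(\xi_1,\xi_2)$ lies in a parallelogram of area at most $\Delta^2/|\sigma-\sigma'|$. Using this when $d(p,p')>2\Delta$, and the bound for one point otherwise, we get
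\[\Prob(p,p'\in Q)\lesssim\Delta^2/d(p,p').\]

Keep only the cells along which the normal to $\partial X_0$ makes an angle less than $\pi/3$ with $u$. There are $\gtrsim J$ of them, since the normal is Lipschitz and takes every direction. Two points $p$ and $p+u$ of such a cell have $|h-h'|\gtrsim|u|/A$ and $|\sigma-\sigma'|\lesssim J|u|$. Since $JA\to0$ and $c_0$ is small, they violate \eqref{eq:both}. So we may ignore the pairs with difference $\pm u$.

By \eqref{eq:sep}, all other pairs satisfy $|p-p'|\gtrsim t^{-0.51}$. Fix $p$ in the cell. As $|p-p'|\lesssim d(p,p')$, a packing argument bounds the sum of $1/d(p,p')$ over those $p'$ with $d\le t^{-0.1}$ by $O(t^{1.02}\,t^{-0.1})=o(\mathcal N)$. For $t^{-0.1}\le R\lesssim1$, Lemma \ref{lem:count} shows that $O(\mathcal NR^2)$ points of the cell have $d\le R$. Summing over dyadic $R$ gives $\sum_{p'}1/d(p,p')\lesssim\mathcal N$. There are $O(\mathcal N)$ choices of $p$, and the bound follows.
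\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}
Since $T_X$ is ergodic, it suffices to apply Proposition \ref{prop:crit} with $E=\{0\}$. Take $Y=X$, and let $Z$ be a fixed disk containing every $X$. Label the returns by the $\eta\in L$ with $t_\eta>0$ and $|v_\eta|\le\operatorname{diam}Z$, with
\[Y_\eta=X\cap(X-v_\eta),\qquad m_\eta(x)=\#(P(x,t_\eta)\cap X),\qquad R_\eta x=x+v_\eta.\]
Define $\Gamma_M$ by $M\le t_\eta<2M$, adding the labels with $t_\eta<1$ to $\Gamma_1$. Condition (2) holds with $\chi(x)=e(k\cdot x)$ for almost any $k\in\R^2$.

To check condition (1), let $\|\theta\|$ be bounded below, let $\eta\in\Gamma_M$, and put $t=t_\eta$. Write $|I_\eta|^2$ as an integral over $(x,y)\in Z^2$. Its integrand contains the factor $e(\theta D)$, where
\[D=\#(P(x,t)\cap X)-\#(P(y,t)\cap X).\]
Given $\rho_0$, the number $D$ is a constant plus independent contributions $D_i$ from the cells. The conditions $x,y\in Y_\eta$ involve at most four cells. So the conditional expectation of the integrand is bounded by the product of $|\E\,e(\theta D_i)|$ over the other cells.

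Let $D_i^+$ be the value of $D_i$ after $\xi_3$ is increased by $\Delta$. This changes the law of $\xi$ by $\Delta$ in total variation, so
\begin{equation}\label{eq:cell}
2\,|\E\,e(\theta D_i)|\le2-\|\theta\|^2\,\Prob\big(|D_i^+-D_i|=1\big)+2\Delta.
\end{equation}
Let $u=y-x-v_\zeta$ be shortest subject to $|t_\zeta|<t$. Exchanging $x$ and $y$ if necessary, assume that $s=t_\zeta\ge0$. Call $(\eta,\zeta)$ \term{exceptional} if $s<M^{0.1}$, or if some $\zeta'\in L$ has $|t_{\zeta'}|<s$ and $|v_\eta-v_{\zeta'}|\le s^{-0.9}$.

\medskip
\textbf{Case 1:} $|u|\ge(\log M)^2/M$. Apply Lemma \ref{lem:sliver}. The last term of \eqref{eq:cell} is negligible because $\mathcal N\to\infty$. The product over the cells is at most
\[\exp\big(-c\min(J,M|u|)\big)=O(M^{-3}).\]

\textbf{Case 2:} $|u|<(\log M)^2/M$ and $(\eta,\zeta)$ is not exceptional. The orbit segments of $x$ and of $y-u=x+v_\zeta$ overlap, and cancelling the overlap gives
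\[\one_{P(x,t)}-\one_{P(y-u,t)}=\one_{P(x,s)}-\one_{P(x+v_\eta,s)}.\]
Apply Lemma \ref{lem:sliver} to the two sets on the right. Their shortest vector is longer than $s^{-0.9}$, and $s^{0.1}\ge J$. So in $\gtrsim J$ cells the sliver contains exactly one of their points with probability $\gtrsim1$.

It remains to replace $y-u$ by $y$. For a given $p$, exactly one of $p$ and $p+u$ lies in $Q$ with probability $O(|u|/A)$, as we see by averaging over $\xi_1$. Only the $O(MA/J)$ points of $P(y-u,t)$ in the cell can do this. So the replacement changes the count in $Q$ with probability $O(M|u|/J)=O(1/\log M)$. By \eqref{eq:cell}, the product over the cells is at most $e^{-cJ}=O(M^{-3})$.

\medskip
\textbf{Case 3:} $|u|<(\log M)^2/M$ and $(\eta,\zeta)$ is exceptional. Each pair $(\eta,\zeta)$ accounts for a set of $(x,y)$ of measure $O((\log M)^4M^{-2})$. We count these pairs, noting that $v_\zeta$ and $v_{\zeta'}$ are bounded.

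There are $O(M^{1.1})$ pairs with $s<M^{0.1}$. Consider the others with $S\le s<2S$. Since $\zeta'\ne\eta$, \eqref{eq:sep} forces $S^{-0.9}\gtrsim M^{-0.51}$, so $S\lesssim M^{0.57}$. There are $O(S)$ choices for each of $\zeta$ and $\zeta'$. By \eqref{eq:sep} there are then $O(M^{1.02}S^{-1.8})$ choices of $\eta$. Summing $M^{1.02}S^{0.2}$ over dyadic $S$ gives $O(M^{1.14})$ pairs in all.

\medskip
The three cases together give
\[\sum_{\eta\in\Gamma_M}\E\,|I_\eta(f,g;\theta)|^2\lesssim M^{-0.85}.\]
By Lemma \ref{lem:count}, the frequencies of $I_\eta$ lie within $O(M^{0.7})$ of $t_\eta|X|/\operatorname{covol}L$. Lemma \ref{lem:orth} now yields condition (1) with $c=0.15$. \qed

\section{Parameter space of cut-and-project REMs}

The proof of Theorem \ref{thm:rem} is probabilistic and uses a very large number of rectangles. Theorem \ref{thm:smooth} uses infinitely many parameters, and says nothing about any one prescribed domain. In particular, neither theorem covers the maps $T_X$ on the square or on the round disk. We expect that varying the lattice alone supplies enough randomness.

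\begin{conj}
If $X$ is a square or a disk, then $T_X$ has countable Lebesgue spectrum for almost every lattice $L$.
\end{conj}

\end{document}
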